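\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\MM}{\mathbb M}
\newcommand{\VV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\bs}{\mathbf s}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
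\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Nord}{N^{\mathrm{ord}}}
\newcommand{\Nadm}{N^{\mathrm{adm}}}

\begin{document}

\title[Uniformization of arbitrary curves in large characteristic]{Uniformization via Higgs-de Rham flows for arbitrary curves in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lan, Sheng, Yang and Zuo proved that a generic hyperbolic curve over $\bar{\mathbb F}_p$ has a lifting to the Witt vectors on which the rank two Higgs bundle with maximal Higgs field is two-periodic. We remove the genericity assumption when $p$ is large in terms of the type $(g,r)$, provided $3g-3+r\ge2$. Every curve then has at least $c\,p^{3g-3+r}$ such liftings, where $c=c(g,r)>0$. In the language of $p$-adic Teichm\"uller theory, every such curve is hyperbolically ordinary, and almost all of its nilpotent admissible indigenous bundles are ordinary. For each of these types, this answers a question of Mochizuki for smooth curves outside finitely many characteristics.
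\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hitchin \cite{Hi} recovered the uniformization of a compact Riemann surface from a single Higgs bundle. Lan, Sheng, Yang and Zuo \cite{LSYZ} found a $p$-adic counterpart, in which the self-duality equation is replaced by the periodic Higgs-de Rham flows of \cite{LSZ}. Hitchin's argument applies to every surface of genus at least two. Theirs proceeds by degeneration and applies to a generic curve. We prove their theorem for every curve, once $p$ is large in terms of the topological type.

Let $p$ be an odd prime, $k=\bar{\mathbb F}_p$, $W=W(k)$ and $W_i=W/p^i$. A \emph{$(g,r)$-curve} $(X,D)$ is a smooth projective curve of genus $g$ with $r$ marked points. We write
\[
\Omega=\Omega^1_X,\qquad \omega=\Omega(D),\qquad d=2g-2+r,\qquad n=3g-3+r.
\]
Suppose that $d>0$ and that $r$ is even. A Higgs bundle with maximal Higgs field is
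\begin{equation}\label{higgs}
(E,\theta)=(L\oplus L^{-1},\theta),\qquad L^2\cong\omega,\quad \theta:L\xrightarrow{\ \sim\ }L^{-1}\otimes\omega .
\end{equation}
A $W_2$-lifting of $(X,D)$ defines an inverse Cartier transform $C^{-1}$ (\cite{OV}, \cite[\S6]{LSYZ}), and $H=C^{-1}(E,\theta)$ is an extension of $F^*L$ by $F^*L^{-1}$, where $F$ is the Frobenius. Call the lifting \emph{admissible} if $H$ has a Hodge filtration $Fil$ with
\[
Gr_{Fil}\circ C^{-1}(E,\theta)\cong(E,\theta)\otimes(\mathscr L,0),\qquad \mathscr L^2\cong\cO_X .
\]
Let $s$ be the composite $Fil\to H\to F^*L$. Call an admissible lifting \emph{ordinary} if
\begin{equation}\label{ordinary}
H^1(X,L^{-2})\xrightarrow{F^*}H^1(X,F^*L^{-2})\xrightarrow{\check s^2}H^1(X,L^{-2})
\end{equation}
is injective. The main theorem of \cite{LSYZ} is the conjunction of the following two statements.

\begin{theorem}[{\cite[Theorem 2.5, \S5 and Proposition 4.11]{LSYZ}}]\label{known}
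\textup{(1)} An ordinary $W_2$-lifting of any $(g,r)$-curve extends to a tower of log smooth liftings $(X_i,D_i)/W_i$ over which $(E,\theta)$ lifts to a compatible system of two-periodic Higgs-de Rham flows.

\textup{(2)} A generic $(g,r)$-curve has an ordinary $W_2$-lifting.
\end{theorem}

Our main theorem is the following.

\begin{theorem}\label{main}
Assume that $n\ge2$ and that $r$ is even. There are constants $p_0$ and $c>0$, depending only on $(g,r)$, with the following property. Let $p\ge p_0$, let $(X,D)$ be \emph{any} $(g,r)$-curve over $k$, and let $(E,\theta)$ be as in \eqref{higgs}. Then there are at least $c\,p^n$ towers of log smooth liftings
\[
(X,D)=(X_1,D_1)\hookrightarrow(X_2,D_2)\hookrightarrow\cdots\hookrightarrow(X_i,D_i)\hookrightarrow\cdots,
\]
with ordinary and pairwise distinct $W_2$-liftings, over each of which $(E,\theta)$ lifts to a compatible system of two-periodic Higgs-de Rham flows.
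\end{theorem}

The passage from flows to representations in \cite[Corollary 1.3]{LSYZ} now gives:

\begin{corollary}
Under the same assumptions, every $(g,r)$-curve over $k$ has a lifting $(X_\infty,D_\infty)$ over $W$ together with an irreducible crystalline representation
\[
\pi_1\bigl((X_\infty-D_\infty)[1/p]\bigr)\to \mathrm{GL}(2,W(\mathbb F_{p^2}))
\]
whose associated Higgs bundle lifts \eqref{higgs}.
\end{corollary}

Admissible and ordinary liftings correspond to Mochizuki's nilpotent admissible and nilpotent ordinary indigenous bundles \cite{Mo1}, which also make sense for odd $r$. Let $\Nadm$ be the number of the former, counted with multiplicity, and $\Nord$ the number of the latter. One has $\Nord\le\Nadm\le p^n$; see \S\ref{outline}. We prove the following more precise result, in which the exponent $n$ is therefore optimal.

\begin{theorem}\label{count}
Assume that $n\ge2$. There is $c=c(g,r)>0$ such that, for every $\varepsilon>0$ and all $p\ge p_0(g,r,\varepsilon)$, every $(g,r)$-curve over $\bar{\mathbb F}_p$ satisfies
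\[
\Nord\ge c\,p^n\qquad\text{and}\qquad \Nord\ge(1-\varepsilon)\Nadm .
\]
\end{theorem}

A curve with $\Nord>0$ is called \emph{hyperbolically ordinary}. In particular, a $(g,r)$-curve over a number field with $n\geq2$ has hyperbolically ordinary reduction at all but finitely many primes. Mochizuki proved that a generic curve is hyperbolically ordinary \cite{Mo1}, and asked whether every pointed stable curve is \cite[Introduction, \S2.1]{Mo2}. Hoshi \cite{Ho} proved this for hyperelliptic curves of genus at most five in characteristic three. In another direction, Xu and Zhu \cite{XZ} attach to \eqref{higgs}, on any projective $p$-adic curve of genus at least two, a $\C_p$-representation of the geometric fundamental group. Their theorem does not assert periodicity or crystallinity.

One would like to have the existence statement in Theorem \ref{main} for every odd prime. We do not prove this, and our argument gives no explicit value of $p_0$.

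Several tools come from elsewhere. The scheme of nilpotent indigenous bundles and its Jacobian are due to Mochizuki \cite{Mo1}. The commuting operators of \S\ref{sov} come from Sklyanin's separation of variables \cite{Sk}, in the form given by Enriquez and Rubtsov \cite{ER}. The passage from divisors to extensions is Drinfeld's \cite{Dr}; for its relation to separation of variables see \cite{Fr,DT}. Proposition \ref{noncentral} is modelled on the Hecke eigenproperty of Beilinson and Drinfeld \cite{BD}, but we prove it directly. Our contribution is to use these operators to control the Jacobian on a fixed curve.

\section{Outline of the proof of the main theorem}\label{outline}

From now on $n\ge2$. Then $d\ge2$, and $\omega\otimes\Omega$ has no base points. Fix a basis $q_1,\dots,q_n$ of $B=H^0(X,\omega\otimes\Omega)$ and a separating function $y$ on $X$. We use $dy$ to write differentials as functions, and put $\partial=d/dy$.

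Indigenous bundles form a $B$-torsor \cite[Ch.~I, \S2]{Mo1}. They correspond to differential operators $\omega^{-1/2}\to\omega^{1/2}\otimes\Omega$ of the form
\[
\partial^2-q,\qquad q=q_0+b,\qquad b=\sum u_iq_i ,
\]
where $q=-1/(4x^2)+O(1/x)$ in a local coordinate $x$ at a marked point. Square roots only serve to twist differential operators, and need not exist globally. Let $S=k[u_1,\dots,u_n]$.

The universal flat bundle has the rational basis $\bs,\partial\bs$, with $\partial^2\bs=q\bs$. Its $p$-curvature $\psi=\partial^p$ is traceless and horizontal. Hence
\[
\psi\bs=h\,\partial\bs-\tfrac12h'\bs,\qquad \Delta h=0,\qquad\text{where }\Delta=\partial^3-4q\partial-2q' .
\]
Here $h\in S\otimes H^0(\omega^{p-1})$, and its leading form in $u$ is $b^{(p-1)/2}$. The scalar $\psi^2$ is horizontal and vanishes on $D$, so
\[
\psi^2=\sum_jV_j\,q_j^p,\qquad V_j=u_j^p+(\text{terms of lower degree})\in S .
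\]
The algebra $R=S/(V_1,\dots,V_n)$ has dimension $p^n$, and $\Spec R$ is the scheme of nilpotent indigenous bundles \cite[Ch.~II, \S2]{Mo1}. A point of it is \emph{admissible} if $\psi$ vanishes nowhere on $X$, and $\Nadm$ is the length of the admissible locus. A point is \emph{ordinary} if the Jacobian $J=\det(\partial V_j/\partial u_i)$ is nonzero there.

We regard $J$ as one minor of a period matrix. Put
\[
\cH=\mathbb H^1\bigl(X,\ S\otimes\omega^{-1}\xrightarrow{\Delta}S\otimes\omega\otimes\Omega\bigr).
\]
This is an extension of $S\otimes H^1(\omega^{-1})$ by $S\otimes B$, hence free of rank $2n$. On a cover by two affine opens, a class is given by a cocycle $(v,\phi,\phi^+)$ with $\Delta v=\phi^+-\phi$. We denote it by $\phi$. Fix cocycles $\phi_1,\dots,\phi_{2n}$ forming a basis, with $\phi_i=q_i$ for $i\le n$. The next two lemmas are essentially known, and are proved in the Appendix.

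\begin{lemma}\label{periods}
\textup{(1)} Replacing $q$ by $q+\epsilon\phi$, with $\epsilon^2=0$, changes $\psi^2$ by $\epsilon\,\partial^{p-1}(h\phi)$.

\textup{(2)} The formula $\partial^{p-1}(h\phi)=\sum_j\rho_j(\phi)q_j^p$ defines linear forms $\rho_j:\cH\to S$. They are mutually orthogonal for a symplectic form on $\cH$ whose definition is independent of the characteristic.
\end{lemma}

Let $\Pi=(\rho_j(\phi_a))$, a $2n\times n$ matrix, and let $\cJ\subset S$ be the ideal of its maximal minors. By (1), the top minor is $J$.

\begin{lemma}\label{dictionary}
\textup{(1)} Ordinary points are admissible. Moreover $\Nord=\dim J^2R$, and $\Nadm\le\dim\cJ^mR$ for every $m$.

\textup{(2)} If $r$ is even, the admissible (resp.\ ordinary) points of $\Spec R$ correspond bijectively to the admissible (resp.\ ordinary) $W_2$-liftings.
\end{lemma}

To obtain bounds uniform in the curve, we fix an arbitrary sequence of $(g,r)$-curves over fields $\bar{\mathbb F}_p$ with $p\to\infty$, and a nonprincipal ultrafilter on its index set. Limits are taken along the ultrafilter. Assertions in characteristic $p$ are meant for a set of indices belonging to it, and constants in $O(\cdot)$ are independent of the index.

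The ultraproduct of the ground fields is isomorphic to $\C$, and the sequence defines a $(g,r)$-curve over $\C$. An object of finite presentation over $\C$ is defined over a finitely generated subring. The inclusion of that subring is induced by homomorphisms to the fields $\bar{\mathbb F}_p$, so the object has \emph{reductions} in the usual sense. We choose $y,q_0,q_i,\phi_a$ over $\C$ and reduce them, and we use the letters $X,S,\cH,\dots$ in both characteristics. The elements $h,\Pi,J$ exist only in characteristic $p$. For a sequence of ideals $I\subset S$ put
\[
\mu(I)=\lim\ p^{-n}\dim IR .
\]

For a symplectic space $H$ of dimension $2n$ in characteristic zero, let $\Gamma_m(H)$ be the space of sections of $\cO(m)$ on the Grassmannian of Lagrangian quotients of $H$. It is a quotient of $\Sym^m\bigwedge^nH$ and an irreducible representation of $\mathrm{Sp}(H)$. Its dimension $\gamma_m$ is a polynomial in $m$.

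The proof has two steps. The first shows that $J$ is as large in $R$ as all the minors together. The second shows that the minors together are large.

\begin{theorem}\label{stepA}
For every $m\ge3$ one has $\mu(J^2)\ge(\gamma_{m-2}/\gamma_m)\,\mu(\cJ^m)$.
\end{theorem}

\begin{theorem}\label{stepB}
One has $\inf_m\mu(\cJ^m)>0$.
\end{theorem}

For Theorem \ref{stepA}, we embed $S$ in a skew field of differential operators and show that the products of $m$ minors span a simple bimodule (\S\S\ref{spectral}--\ref{slope}). Theorem \ref{stepB} is proved in \S\ref{intersection} by intersection theory.

\begin{proof}[Proof of Theorems \ref{main} and \ref{count}]
Let $m\to\infty$ in Theorem \ref{stepA}. Lemma \ref{dictionary} gives
\[
\lim p^{-n}\Nord\ \ge\ \inf_m\mu(\cJ^m)\ \ge\ \lim p^{-n}\Nadm ,
\]
and the middle term is positive by Theorem \ref{stepB}. Hence there is no sequence of curves with $p\to\infty$ along which $p^{-n}\Nord\to0$, and none along which $\Nord<(1-\varepsilon)\Nadm$. This is Theorem \ref{count}. Theorem \ref{main} follows by Lemma \ref{dictionary}(2) and Theorem \ref{known}(1).
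\end{proof}

\section{The spectral curves}\label{spectral}

This section collects what we need at the level of principal symbols. We work over $\C$, except in Lemma \ref{leading}.

Let $B^\circ\subset B$ consist of those $b$ which have simple zeros as sections of $\omega^2$. For $b\in B^\circ$ let $\pi:\Sigma_b\to X$ be the double cover $\xi^2=b$. The anti-invariant parts of $H^1(\Sigma_b,\C)$ form a symplectic local system $\VV$ of rank $2n$. The forms $q_i\,dy/\xi$ are a basis of its holomorphic part.

\subsection{Monodromy}

\begin{lemma}\label{monodromy}
The monodromy group of $\VV$ is Zariski dense in $\mathrm{Sp}_{2n}$.
\end{lemma}

\begin{proof}
For type $(2,0)$, divide $X$ by the hyperelliptic involution. For type $(1,2)$, divide by the involution with rational quotient that exchanges the marked points. This identifies $B$ and, generically, $\VV$ with those of a curve of type $(0,6)$, respectively $(0,5)$. In all other cases $\omega\otimes\Omega$ is very ample, so we may assume this.

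The divisorial components of $B-B^\circ$ are the $r$ hyperplanes given by the marked points and, unless $n=2$, the cone over the dual variety of $X$. At a general point of each, exactly two branch points meet. Thus the monodromy group is generated by nonzero powers of transvections in vanishing cycles. Each such cycle lies over an arc joining a moving zero of $b$ to a marked point or to another moving zero. Cycles belonging to the same component are conjugate up to sign.

The total space of the family $\Sigma_b$ is birational to $X\times\mathbb A^n$. By the global invariant cycle theorem \cite[4.1.1]{De1}, $\VV$ has no invariants, so the vanishing cycles span. Monodromy is transitive on the moving zeros, since their incidence variety is a vector bundle over $X$. Hence any two components have vanishing arcs with exactly one common endpoint. The corresponding cycles have odd intersection number.

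A nonzero invariant subspace therefore contains one vanishing cycle, and then all of them. Finally, an irreducible Lie subalgebra of $\mathfrak{sp}_{2n}$ generated by logarithms of transvections is $\mathfrak{sp}_{2n}$ \cite[5.11]{De2}.
\end{proof}

For $\nu\ge n$ let $\cC_\nu$ be the total space of the family $\Sigma_b^\nu$. It is irreducible of dimension $\nu+n$. A dense open part of it embeds in $T^*X^\nu$, whose points we write as $(x_j,\xi_j)_j$. Let $P_b^\nu$ be the component of $\Pic\Sigma_b/\pi^*\Pic X$ containing the classes of degree $\nu$. It depends only on the parity of $\nu$. The Abel map $\Sigma_b^\nu\to P_b^\nu$ pulls back a basis of invariant forms to
\[
\zeta_i=\sum_jq_i(x_j)\,dy(x_j)/\xi_j ,
\]
and it is dominant because $\det(q_i(x_j))_{i,j\le n}\neq0$.

We shall use the following observation twice. Let $\ell=\sum c_j\xi_j^2$ with $c_j\in\C(X^\nu)$, and suppose that the sums $\lambda_i=\sum_jc_jq_i(x_j)$ are constant. For fixed $b$, the function $\ell$ differs by a constant from $\sum c_j(\xi_j^2-b(x_j))$. Hence
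\begin{equation}\label{flow}
\text{the vector field $\{\ell,\cdot\}$ is tangent to $\Sigma_b^\nu$, and $\zeta_i$ takes the value $2\lambda_i$ on it.}
\end{equation}

Put $\cF=\C(\cC_n)=\C(T^*X^n)$. It is a regular extension of $\C(u)=\C(B)$.

\begin{lemma}\label{poisson}
Let $\C(u)\subsetneq\cF_1\subset\cF$ be a subfield stable under the derivations $\vartheta_i=\{u_i,\cdot\}$. Then $\cF$ is algebraic over $\cF_1$.
\end{lemma}

\begin{proof}
By \eqref{flow}, the $\vartheta_i$ lift a basis of invariant vector fields on the generic $P_b^n$. The space of derivations of $\cF$ killing $\cF_1$ is stable under each $[\vartheta_i,\cdot]$. Its reduced echelon basis with respect to the $\vartheta_i$ therefore has coefficients in $\C(u)$. So the general fibres of the rational map defined by $\cF_1$ map to algebraic leaves of a linear foliation on $P_b^n$. These are translates of an abelian subvariety, which is proper since $\cF_1$ is transcendental over $\C(u)$. By Lemma \ref{monodromy} the generic Prym variety is geometrically simple, so the subvariety is zero.
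\end{proof}

Let ${}^*\cF\supset\cF$ be the ultraproduct of the fields $k(T^*X^n)$. Derivations of $\cF$ act on it through their reductions. Let $J_0$ be the homogeneous part of $J$ of degree $n(p-1)/2$, which is the largest degree that can occur.

\begin{lemma}\label{leading}
We have $J_0\neq0$. For $m\geq1$, the differential $\cF$-module $\mathcal W_m\subset{}^*\cF$ generated by $J_0^m$ is simple of dimension $\gamma_m$.
\end{lemma}

\begin{proof}
In characteristic $p$, the Cartier operator maps $H^1_{dR}(\Sigma_b)$ horizontally onto the Frobenius twist of the space of holomorphic forms. Its kernel is the conjugate filtration, which is Lagrangian; see \cite[\S2]{Ka}. On an anti-invariant class $f\,dy/\xi$ it is given, up to sign, by
\[
\partial^{p-1}(f/\xi)=\xi^{-p}\,\partial^{p-1}(b^{(p-1)/2}f)=\xi^{-p}\sum_j\kappa_j(f)\,q_j^p .
\]
The forms $\kappa_j$ thus define a nonzero horizontal map $\Gamma_m(\VV_{dR})\otimes\cF\to{}^*\cF$. The source is simple by Lemma \ref{monodromy}, since a dominant base change replaces the monodromy group by a subgroup of finite index. So the map is injective. The $m$-th power of $\bigwedge_iq_i\,dy/\xi$ is nonzero in $\Gamma_m$, and its image is $\det(\kappa_j(q_i))^m=J_0^m$.
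\end{proof}

\subsection{A first integral}\label{integral}

Fix $l\ge n$ and put $\nu=n+2l$. For a general point of $X^\nu$ let $\cN=\cO(\sum x_j)$, and let $e\in H^0(\cN)$ vanish at the $x_j$. For $v\in H^0(\cN\otimes\omega^{-1})$ put
\begin{equation}\label{ell}
c_j(v)=v(x_j)/e'(x_j),\qquad \ell_v=\sum_jc_j(v)\,\xi_j^2 .
\end{equation}
The residue theorem gives $\sum_jc_j(v)b(x_j)=0$ for $b\in B$. As $h^0(\cN\otimes\omega^{-1})=2l$ and $h^0(\omega^{-1})=0$, these are all the linear relations among the $b(x_j)$.

Let $Y$ be the bundle over $\Pic^\nu X$ whose fibre at $\cN$ is the projective space of lines in $H^0(\cN)^*$. It has dimension $\nu$. The linear form
\[
f(t)=\sum_j\xi_j\,t(x_j)/e'(x_j),\qquad t\in H^0(\cN),
\]
defines a symmetric rational map $T^*X^\nu\dashrightarrow Y$.

\begin{proposition}\label{first}
The map $\cC_\nu\dashrightarrow Y$ is dominant. There is $a\in\C(Y)$ whose pull-back to $\cC_\nu$ is not in $\C(u)$, and such that $\{\ell_v,a\}$ vanishes on $\cC_\nu$ for every $v$ depending rationally on $\cN$.
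\end{proposition}

\begin{proof}
By Serre duality, $f$ is the class of an extension
\[
0\to\cN^{-1}\to\mathcal I\to\omega^{-1}\to0
\]
with a splitting over $D$. The splitting gives $\mathcal I$ a quasi-parabolic structure. At a point $(\tilde x_j)$ of $\Sigma_b^\nu$ the extension is, up to sign,
\[
\mathcal I=\pi_*\cO\bigl(-\textstyle\sum\tilde x_j\bigr)=\{(\alpha,\beta)\in\cO\oplus\omega^{-1}:\ \alpha(x_j)+\xi_j\beta(x_j)=0\text{ for all }j\}.
\]
Multiplication by $\xi$ is a Higgs field on $\mathcal I$, and the parabolic lines are the kernels of its residues. So the projectivized quasi-parabolic bundle depends only on the image of $(\tilde x_j)$ in $P_b^\nu=P_b^n$.

We claim that in general its endomorphisms are scalar. By semicontinuity on $P_b^n$ we may check this with $n$ points in place of $\nu$. Then $\cN$ is general of degree $n$, so $H^0(\cN\otimes\omega^{-1})=H^0(\Omega\otimes\cN^{-1})=0$. Also $f\ne0$, because $h^0(\cN)=d\ge2$ and the $\xi_j$ are independent. The first vanishing shows that an endomorphism preserves $\cN^{-1}$. Since $f\ne0$, its two diagonal entries agree. The second vanishing then shows that it is scalar.

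By Riemann-Roch, such a bundle carries an $n$-dimensional space of traceless Higgs fields whose residues kill the parabolic lines. The Higgs field and the subbundle $\cN^{-1}$ determine $b$ and the divisor $\sum\tilde x_j$. So the general fibres of $\cC_\nu\dashrightarrow Y$ have dimension at most $n$, and the map is dominant.

The map from $Y$ to the $n$-dimensional stack of quasi-parabolic $\mathrm{PGL}_2$-bundles is smooth, since $H^1(\cN\otimes\omega^{-1})=0$. The general bundle has finite automorphism group. Hence the rational functions of the bundle form a subfield of $\C(Y)$ of transcendence degree $n$. They are constant on the fibres of the Abel map, so $\{\ell_v,\cdot\}$ kills them on $\cC_\nu$ by \eqref{flow}. They are homogeneous of degree zero in $\xi$, and the degree zero part of $\C(u)$ has transcendence degree $n-1$. So one of them is not in $\C(u)$.
\end{proof}

\section{Separation of variables}\label{sov}

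We now realize $S$ as a ring of differential operators and lift the function $a$ to an operator.

\subsection{General discussion}

Let $\cA_\nu=\C(X^\nu)[\partial_1,\dots,\partial_\nu]$. Let $\mathcal M_\nu$ be the external tensor product over $S$ of $\nu$ copies of the universal flat bundle. It is an $\cA_\nu\otimes S$-module with a generator $\bs$ satisfying $\partial_j^2\bs=q(x_j)\bs$. It is free over $\C(X^\nu)\otimes S$ on the elements $\partial^I\bs$, where $\partial^I$ runs over the squarefree monomials.

Take $\nu=n$, write $\cA=\cA_n$, and give the $u_i$ degree two. The associated graded module of $\mathcal M_n$ is
\[
\C(X^n)[u,\xi]/(\xi_j^2-b(x_j))_j=\C(X^n)[\xi].
\]
So $\mathcal M_n$ is free over $\cA$ on $\bs$. The action of $S$ thus identifies $S$ with a subring of $\cA$, and
\begin{equation}\label{free}
\cA=\bigoplus_I\C(X^n)\,\partial^I\otimes_\C S .
\end{equation}
The principal symbol of an element of $S$ is its leading form, viewed in $\cF$. We write $\sigma$ for principal symbols.

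Let $Q_j$ be the skew field of fractions of the Noetherian domain $\C(X^{n+j})[\partial_1,\dots,\partial_n]$, and put $Q=Q_0$. We call the additional points $z_1,\dots,z_j$; their functions are central. Orders and symbols extend multiplicatively to $Q_j$. If $\{\sigma\alpha,\sigma\beta\}$ is nonzero, it equals $\sigma([\alpha,\beta])$.

All this makes sense in characteristic $p$, with crystalline differential operators, so that no relation is imposed on $\partial_i^p$. The skew field $Q_j$ embeds in the ultraproduct ${}^*Q_j$ of its characteristic $p$ versions. The embedding respects derivations, orders, symbols and Laurent expansions in the $z_i$.

Return to $\nu=n+2l$, and write $\nabla_i=\partial_{n+i}$ and $\eta_i=\xi_{n+i}$. Let $\MM$ be obtained from $\mathcal M_\nu$ by extending scalars from $\C(X^\nu)[\partial_1,\dots,\partial_n]$ to $Q_{2l}$. It is a left $Q_{2l}$-vector space with basis $\nabla^I\bs$, $I\subset\{1,\dots,2l\}$, and the $\nabla_i$ act on it as commuting connections. Let $\EE$ be the ring of $Q_{2l}$-linear endomorphisms of $\MM$ that commute with the $\nabla_i$ and with the permutations of the $z_i$. It contains $S$, which acts by right multiplication on coefficients.

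For $0\ne w=\sum\beta_I\nabla^I\bs$, let $\sigma(w)$ be the sum of $\sigma(\beta_I)\eta^I$ over those $I$ for which $\operatorname{ord}\beta_I+|I|$ is largest. This is a nonzero element of the field $\C(\cC_\nu)$, which has the basis $\eta^I$ over $\C(T^*X^n\times X^{2l})$. The symbol is multiplicative for the actions of $\cA_\nu$ and $Q_{2l}$. So the elements $\nabla^Iw$ have linearly independent symbols $\eta^I\sigma(w)$, and form a basis of $\MM$. Thus $\MM$ is a simple module with connection, and \emph{$\EE$ is a division ring}.

\begin{proposition}\label{noncentral}
The subring $S$ is not central in $\EE$.
\end{proposition}

\subsection{Proof of Proposition \ref{noncentral}}

\emph{Step 1.} Choose a small affine open subset $P$ of $\Pic^\nu X$, with \'etale coordinates $\tau_i$, over which the bundles with fibres $H^0(\cN)$ and $H^0(\cN\otimes\omega^{-1})$ are trivial. Let $e_0,\dots,e_N$ be linear coordinates on the first, and let $v$ run through a basis of the second. The part of $\Sym^\nu X$ over $P$ is $P\times\mathbb P^N$, with $N\ge2$. After shrinking $P$, the norm of $\omega$ is $\cO(d)$ there. Put
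\[
L_v=\sum_jc_j(v)\bigl(\partial_j^2-q_0(x_j)\bigr).
\]
Intrinsically, the $j$-th term applies $\partial^2-q_0:\omega^{-1/2}\to\omega^{1/2}\otimes\Omega$ in the $j$-th variable, multiplies by $v/e$, and takes the residue at $x_j$. So $L_v$ is an operator $\cO(-d/2)\to\cO(-d/2-1)$, regular away from the diagonals. At a general point of the diagonal $x_1=x_2$, in a local coordinate $t$, its first two terms are $(M_1-M_2)/(t_1-t_2)$. Here $M_1$ is regular and $M_2$ is its conjugate under the transposition. This preserves regular symmetric functions. Hence $L_v$ is regular on all of $P\times\mathbb P^N$.

By the Euler sequence and $H^1(\mathbb P^N,\cO(i))=0$, the symbol of a global operator between these twists is polynomial. By induction on the order, $L_v$ is therefore induced by an operator on $P\times\mathbb A^{N+1}$ with regular coefficients, of order two and homogeneous of degree $-1$ in $e$. Such an operator is an $\cO(P)$-linear combination of terms
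\[
e_i\,\partial_{e_j}\partial_{e_{j'}},\qquad\partial_{e_j}\partial_{\tau_i},\qquad\partial_{e_j}.
\]
Consequently $\delta_v=[L_v,\cdot]$ is a derivation of degree one of the commutative graded ring $\C(P)[\partial_{e_0},\dots,\partial_{e_N}]$.

\emph{Step 2.} Differentiation in the direction $t\in H^0(\cN)$ moves $x_j$ by $-t(x_j)/e'(x_j)$, so its symbol is $-f(t)$. The graded ring above is thus the homogeneous coordinate ring of the generic fibre of $Y$. Write the function $a$ of Proposition \ref{first} as $A_1/A_2$, with $A_1,A_2$ coprime and homogeneous of the same degree. On $\cC_\nu$, where $\ell_v=0$, we have $\delta_va=\{\ell_v,a\}=0$. By dominance, $\delta_va=0$ identically. Coprimality gives $\delta_vA_i=\lambda_vA_i$ for $i=1,2$, with a common linear form $\lambda_v$. That is,
\begin{equation}\label{intertwine}
(L_v-\lambda_v)A_i=A_iL_v,\qquad i=1,2 .
\end{equation}

\emph{Step 3.} Trivialize $\cO(-d/2)$ rationally by means of $dy$, and $\cO(1)$ by $e_0$. The operators above become symmetric elements of $\cA_\nu$, and $(L_v-\lambda_v)A_i\in\cA_\nu L_v$ by \eqref{intertwine}. Since $L_v\bs=\sum c_j(v)b(x_j)\bs=0$, the operators $L_v-\lambda_v$ kill both $A_1\bs$ and $A_2\bs$. These two elements have nonzero symbols, again by dominance.

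Let $\MM'$ be the quotient of $Q_{2l}[\nabla_1,\dots,\nabla_{2l}]$ by the left ideal generated by the $L_v-\lambda_v$. The $c_j(v)$ give all relations among the $b(x_j)$, and $\lambda_v$ has order at most one. So for each $i$ the ideal contains $\nabla_i^2$ plus terms of degree at most one in the $\nabla$'s. Hence $\dim\MM'\le2^{2l}$. The two maps $\MM'\to\MM$ with $1\mapsto A_i\bs$ are onto, because $\MM$ is simple, so they are isomorphisms. We obtain a unique horizontal automorphism $U$ of $\MM$ with $U(A_2\bs)=A_1\bs$. By uniqueness it commutes with permutations, so $U\in\EE$. Expanding $\bs$ in the basis $\nabla^IA_2\bs$ shows that $\sigma(U\bs)=a$.

Write $U\bs=\sum\beta_I\nabla^I\bs$, and suppose that $U$ commutes with $S$. Then $[u_i,\beta_I]=0$, so every $\vartheta_i$ kills $\sigma(\beta_I)$. The $\vartheta_i$ span the tangent space of $\Sigma_b^n$ generically. Hence the restriction of $a$ to $\Sigma_b^\nu$ does not depend on the first $n$ points. By symmetry it is constant. So $a\in\C(u)$, a contradiction. \qed

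\section{The slope argument}\label{slope}

For $m\ge1$ let $\BB_m\subset{}^*Q$ be the left $Q$-span of the products of $m$ maximal minors of $\Pi$. By Lemma \ref{periods}(2), the $\C(u)$-span of these products is a quotient of $\Gamma_m(\cH\otimes\C(u))$. Hence $\dim_Q\BB_m\le\gamma_m$. The heart of the proof is that $\BB_m$ also admits many right multiplications.

\begin{proposition}\label{bimodule}
For each $m\ge1$ there is a division subring $G\subset Q$, containing $S$ as a noncentral subring, such that $\BB_mG\subset\BB_m$.
\end{proposition}

We first deduce Theorem \ref{stepA} from this.

\subsection{Proof of Theorem \ref{stepA}}

\begin{lemma}\label{simple}
The $(Q,G)$-bimodule $\BB_m$ is simple, and $\dim_Q\BB_m=\gamma_m$.
\end{lemma}

\begin{proof}
Let $\cF_1\subset\cF$ be the field generated by the symbols of elements of $G$. It contains $\C(u)$ and is stable under the $\vartheta_i$. If it were $\C(u)$, we could subtract elements of $\C(u)\subset G$ from any $\alpha\in G$ to make its order arbitrarily negative. This would force $[u_i,\alpha]=0$. So $\cF/\cF_1$ is algebraic by Lemma \ref{poisson}, and the vector fields $\{\sigma\alpha,\cdot\}$, $\alpha\in G^\times$, span the derivations of $\cF$ over $\C$.

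Let $0\ne w\in\BB_m$ have symbol in $\mathcal W_m$. By Lemma \ref{leading}, the iterated Poisson brackets of $\sigma(w)$ with the $\sigma\alpha$ contain a basis of $\mathcal W_m$. Its members are the symbols of the corresponding iterated commutators, which are therefore left linearly independent over $Q$. They lie in $\BB_m$, and there are $\gamma_m$ of them. So they form a basis, and $w$ generates the bimodule.

This applies to $w=J^m$. It gives a basis of $\BB_m$ whose symbols form a basis of $\mathcal W_m$. Hence every nonzero element of $\BB_m$ has symbol in $\mathcal W_m$, and generates.
\end{proof}

In characteristic $p$ we have $\partial_j^{2p}=\sum_iq_i(x_j)^pV_i$ in $\cA$, as one sees by applying both sides to $\bs$. So the $V_i$ are central, and
\[
\bar\cA:=\cA/(V_1,\dots,V_n)=\cA/(\partial_1^{2p},\dots,\partial_n^{2p}).
\]
We take left dimensions over $k(X^n)$, so that $\dim\bar\cA=(2p)^n$. By \eqref{free},
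\begin{equation}\label{compare}
\dim\bar\cA I=2^n\dim_kIR\qquad\text{for every ideal }I\subset S .
\end{equation}
Let $A$ be the reduction of a fixed nonzero operator, and let $\xi_1^{a_1}\cdots\xi_n^{a_n}$ be the leading monomial of its symbol. Then $\bar\cA/\bar\cA A$ is spanned by the monomials not divisible by this one, whence
\begin{equation}\label{small}
\dim\bar\cA/\bar\cA A\le(2p)^n-\prod_j(2p-a_j)=O(p^{n-1}).
\end{equation}

Let $\BB_m^\circ$ be the left span of the products of $m$ minors over the complex ring $\cA$. Its elements are represented by differential operators in characteristic $p$. For a $Q$-subspace $M\subset\BB_m$, choose finitely many generators $w_i\in\BB_m^\circ$ and put
\[
\rk M=\lim\ (2p)^{-n}\dim\textstyle\sum_i\bar\cA w_i .
\]
If $w\in M\cap\BB_m^\circ$, then $Aw\in\sum\cA w_i$ for some $A\ne0$. By \eqref{small}, adding $w$ to the generators does not change the limit, so $\rk M$ is well defined. Choosing generators of $M$ and $M'$ that include generators of $M\cap M'$, we get
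\begin{equation}\label{submodular}
\rk(M+M')+\rk(M\cap M')\le\rk M+\rk M' .
\end{equation}
Moreover $\rk(M\alpha)=\rk M$ for $\alpha\in G^\times$. Indeed, write $\alpha=A_1A_2^{-1}$ with $A_1,A_2\in\cA$, and choose the $w_i$ so that $w_i'=w_i\alpha$ also lies in $\BB_m^\circ$. Then $w_i'A_2=w_iA_1$, and by \eqref{small} right multiplication by $A_1$ or $A_2$ on $\bar\cA$ has kernel of dimension $O(p^{n-1})$.

We finish with the usual argument of Harder-Narasimhan type. Let $\mu_0$ be the infimum of $\rk M/\dim M$ over $M\ne0$, and put $\delta(M)=\rk M-\mu_0\dim M\ge0$. By \eqref{submodular}, $\delta(M+M')\le\delta(M)+\delta(M')$. By Lemma \ref{simple}, $\BB_m$ is the sum of at most $\gamma_m$ translates $M\alpha$ of any nonzero $M$. Hence $\delta(\BB_m)\le\gamma_m\delta(M)$, and taking the infimum gives $\delta(\BB_m)=0$. Therefore
\[
\rk M\ge\frac{\dim M}{\gamma_m}\,\rk\BB_m\qquad\text{for every }M .
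\]
Take $M=\BB_{m-2}J^2$, which has dimension $\gamma_{m-2}$. By \eqref{compare}, $\rk M\le\mu(J^2)$ and $\rk\BB_m=\mu(\cJ^m)$. This proves Theorem \ref{stepA}. \qed

\subsection{An integration lemma}

Let $\mathsf S$ be the symmetric square of the universal flat bundle, over the ring $\C(u)\otimes\C(X)$. It has a basis $\mathbf t,\partial\mathbf t,\partial^2\mathbf t$, with $\partial^3\mathbf t=4q\,\partial\mathbf t+2q'\mathbf t$. Modulo $\partial\mathsf S$ every element has the form $\phi\mathbf t$, and $\phi\mathbf t$ is a derivative exactly when $\phi$ is in the image of $\Delta$. Let $\mathsf H\subset\mathsf S/\partial\mathsf S$ consist of the classes that have a formal Laurent primitive at every point of $X(\C)$.

The classes $\phi_a\mathbf t$ lie in $\mathsf H$, because $\Delta:\omega^{-1}\to\omega\otimes\Omega$ is surjective on completed stalks. At a marked point this follows from $\Delta x^i=(i-1)^3x^{i-3}+\cdots$. They also span $\mathsf H$ over $\C(u)$. Indeed, given a class $\phi\mathbf t\in\mathsf H$, choose a rational $v$ with the same principal parts as formal solutions of $\Delta v=-\phi$ at the poles of $\phi$. Then $(v,\phi,\phi+\Delta v)$ is a cocycle.

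\begin{lemma}\label{integration}
Let $N$ be a finite dimensional $\C(u)$-vector space. Put $\Lambda=Q_{i-1}\otimes N\otimes\mathsf S$, with tensor products over $\C(u)$. Let $\Lambda'$ be its extension of scalars from $Q_{i-1}\otimes_\C\C(X)$ to its skew field of fractions $Q_i$. Then
\[
Q_{i-1}\otimes N\otimes\mathsf H\longrightarrow\Lambda'/\partial\Lambda'
\]
is injective. Its image is stable under every $Q_i$-linear endomorphism $U$ of $\Lambda'$ that commutes with $\partial$.
\end{lemma}

\begin{proof}
The ring $Q_{i-1}\otimes\C(X)$ is finite over a central localization of $Q_{i-1}[y]$. By division with remainder, its finitely generated torsion modules are finite dimensional over $Q_{i-1}$. This applies to finitely generated submodules of $\Lambda'/\Lambda$.

If $0\ne w\in\Lambda'/\Lambda$ had $\partial w=0$, then $w,yw,y^2w,\dots$ would be linearly independent over $Q_{i-1}$, as we are in characteristic zero. So $\partial$ is injective on $\Lambda'/\Lambda$, which gives the first assertion. It follows that $\partial$ is bijective on the finite dimensional space $(\Lambda+U\Lambda)/\Lambda$. So for $w\in\Lambda$ we can write $Uw=w'+\partial w''$ with $w'\in\Lambda$.

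Expansion at a point of $X(\C)$ embeds $Q_i$ in $Q_{i-1}((t))$. If $w$ has a formal primitive there, then so do $Uw$ and $w'$. Expanding $w'$ in a basis of the right $\C(u)$-space $Q_{i-1}\otimes N$ gives the second assertion.
\end{proof}

\subsection{Proof of Proposition \ref{bimodule}}

Take $l=mn$ in \S\ref{sov}, and let $U\in\EE$.

\emph{Step 1: restriction to diagonals.} Expand the matrix of $U$ along $z_1=z_2$ in the parameter $t=y(z_2)-y(z_1)$. Commutation with $\nabla_2$ expresses its $t$-derivative as its commutator with a matrix regular in $t$. Hence it has no pole, and we can take its constant term. We repeat this for the other pairs $(z_{2i-1},z_{2i})$, and rename the remaining points $z_1,\dots,z_l$.

This gives a ring homomorphism $U\mapsto\bar U$ to the endomorphisms of the $Q_l$-space $\bar\MM$ with basis $\nabla^I\bs$. The map $\bar U$ commutes with the connections $\bar\nabla_i=\nabla_{2i-1}+\nabla_{2i}$. It also commutes with the $l$ linear involutions that exchange the two members of a pair.

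The common $(-1)$-eigenspace of the involutions is a line. The projection to it is given by the product $\Wr:\bar\MM\to Q_l$ of the Wronskians. For one pair, the Wronskian sends $\bs,\nabla_1\bs,\nabla_2\bs,\nabla_1\nabla_2\bs$ to $0,1,-1,0$; it is horizontal. Therefore
\[
\Wr(\bar Uw)=\Wr(w)\,\alpha(U)
\]
for an element $\alpha(U)\in Q_l$ with zero derivative in each $z_i$, that is, $\alpha(U)\in Q$. The map $\alpha:\EE\to Q$ is an anti-homomorphism and is the identity on $S$. It is injective because $\EE$ is a division ring. Put $G=\alpha(\EE)$. By Proposition \ref{noncentral}, $S$ is not central in $G$.

\emph{Step 2: integration.} The common $(+1)$-eigenspace is the external product of $l$ copies of $\mathsf S$, with scalars extended to $Q_l$. Apply Lemma \ref{integration} to the variables $z_l,\dots,z_1$ in turn. At each stage the induced endomorphism commutes with the remaining connections, so the lemma applies again. Writing $\phi_{\mathbf a}=\prod_i\phi_{a_i}(z_i)$, we obtain
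\begin{equation}\label{cohomologous}
\bar U(\phi_{\mathbf a}\bs)=\sum_{\mathbf b}\beta_{\mathbf{ab}}\,\phi_{\mathbf b}\bs+\sum_i\bar\nabla_iw_{\mathbf a,i},\qquad\beta_{\mathbf{ab}}\in Q,\quad w_{\mathbf a,i}\in\bar\MM .
\end{equation}

\emph{Step 3: reduction modulo $p$.} The reduction of $U$ commutes with the $p$-curvatures $\nabla_{2i-1}^p$. These are linear, and their matrices are regular along the diagonals. So they induce horizontal endomorphisms $\psi_i$ of $\bar\MM$ commuting with $\bar U$. The horizontal linear form $\kappa=\Wr\circ\,\psi_1\cdots\psi_l$ satisfies
\[
\kappa(\bs)=\prod_ih(z_i),\qquad\kappa(\bar Uw)=\kappa(w)\,\alpha(U).
\]
Apply $\kappa$ to \eqref{cohomologous}, and then differentiate $p-1$ times in each $z_i$. The last sum disappears, because the $p$-th power of each of these derivations vanishes on $Q_l$. The central elements $\prod_iq_{j_i}(z_i)^p$ are linearly independent over $Q$. Comparing their coefficients gives
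\[
\Pi_{a_1j_1}\cdots\Pi_{a_lj_l}\,\alpha(U)=\sum_{\mathbf b}\beta_{\mathbf{ab}}\,\Pi_{b_1j_1}\cdots\Pi_{b_lj_l}\qquad\text{in }{}^*Q .
\]
The coefficients $\beta_{\mathbf{ab}}$ do not depend on $j_1,\dots,j_l$. Divide these indices into $m$ blocks of length $n$ and antisymmetrize in each block. The result says that a product of $m$ minors, multiplied on the right by $\alpha(U)$, lies in $\BB_m$. \qed

\section{The intersection argument}\label{intersection}

It remains to prove Theorem \ref{stepB}. We count indigenous bundles among the inverse Cartier transforms of a complete family of Higgs bundles, chosen independently of $p$.

In this section $F:X\to X'$ is the relative Frobenius, and primes denote Frobenius twists. The curves $X'$ also define a curve over $\C$. Fix any $W_2$-lifting of $(X,D)$. We use the $k$-linear inverse Cartier transform from $X'$ to $X$, constructed by exponential twisting as in \cite[\S6]{LSYZ}. It is exact, applies to families, and is fully faithful on bundles \cite[Theorem 6.1]{LSYZ}. Locally $C^{-1}(\cE,\theta)$ is $F^*\cE$, with residues $F^*\Res\theta$ and $p$-curvature $-F^*\theta$.

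\subsection{A complete family}

An extension $0\to\cO\to\cE\to\omega'\to0$ carries the Higgs field $\cE\to\omega'\to\cE\otimes\omega'$. These Higgs bundles are stable and pairwise nonisomorphic, and they are parametrized by $H^1(\omega'^{-1})=\mathbb A^n$.

\begin{lemma}\label{family}
Over $\C$ there are an integral projective variety $T$ of dimension $n$ and a family $(\cE,\theta)$ on $X'\times T$ of semistable logarithmic Higgs bundles, with fibrewise determinant $\omega'$ and with $\tr\theta=0$, $\theta^2=0$, such that:
\begin{enumerate}
\item the general member belongs to the family $\mathbb A^n$ above;
\item each stable Higgs bundle occurs only finitely often;
\item the class $\lambda=\int_{X'}\bigl(c_2(\cE)-c_1(\cE)^2/4\bigr)$ satisfies $\lambda^n>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add a line in the fibre at an unmarked point, with a small parabolic weight. Then parabolic semistability equals stability. It implies semistability of the Higgs bundle, and is implied by its stability. The parabolic moduli space is fine, and its nilpotent cone is projective \cite{Yo}. Take the closure in it of the resulting $\mathbb P^1$-bundle over $\mathbb A^n$.

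The curves in this closure along which a stable Higgs bundle stays fixed form a family of dimension at most $n$. A general hypersurface section $T$ of large degree contains none of them. This gives (1) and (2). The polarization of the moduli space of semistable Higgs bundles is a determinant of cohomology \cite{Si}. By Riemann-Roch its pull-back to $T$ is a positive multiple of $\lambda$. The classifying map is generically finite, which gives (3).
\end{proof}

Reduce this family modulo $p$. Let $\mathcal P$ be a normalized Poincar\'e bundle, and put
\[
\cV=C^{-1}(\cE,\theta)\otimes\omega^{-(p+1)/2}\otimes\mathcal P^{-1}\qquad\text{on }X\times T\times\Pic^0X .
\]
Let $\varpi$ be the projection to $T\times\Pic^0X$. The sheaf $\mathcal Q=R^1\varpi_*(\cV^*\otimes\Omega)$ has fibres $H^0(\cV)^*$. Let $Z$ be the subscheme defined by its zeroth Fitting ideal.

\begin{lemma}\label{finite}
The scheme $Z$ is finite and contained in $T\times(\Pic^0X)[2]$, and $\mathcal Q\cong\cO_Z$. Moreover $\cO(Z)$ is an $R$-algebra, generated as an $R$-module by a number $e$ of elements independent of $p$.
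\end{lemma}

\begin{proof}
At a point $(t,\mathscr L)$ of $Z$, the flat bundle $H=C^{-1}(\cE_t,\theta_t)$ has degree $pd$ and contains $\omega^{(p+1)/2}\otimes\mathscr L$. Let $Fil$ be the saturation of this subsheaf. If $Fil$ were horizontal, it would be killed by the $p$-curvature. It would then lie in $F^*\ker\theta_t$ and descend to a Higgs subbundle of degree greater than $d/2$, which is impossible. So $Fil\to(H/Fil)\otimes\omega$ is nonzero. Comparing degrees, this map is an isomorphism, $Fil=\omega^{(p+1)/2}\otimes\mathscr L$, and $h^0(\cV)=1$. Hence $\mathcal Q$ is invertible on $Z$, and $\mathbb P(H)$ is a nilpotent indigenous bundle.

A horizontal line subbundle of $H$ injects into $H/Fil$, so it has degree less than $pd/2$. Thus $(\cE_t,\theta_t)$ is stable. The indigenous bundle and $\mathscr L$ determine $H$, hence $(\cE_t,\theta_t)$. So $Z$ is finite by Lemma \ref{family}(2).

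The universal section of $\cV$ over $Z$ defines a Hodge line whose Kodaira-Spencer map is an isomorphism. So $\mathcal P^2$ is trivial over $Z$, and we get a morphism $Z\to\Spec R$. On the part of a closed fibre with given $\mathscr L$, the family of flat bundles is constant. By full faithfulness, so is the family of Higgs bundles.

Now let $T^s$ be the stable locus. The scheme of isomorphisms modulo scalars between members of our family, over $T^s\times T^s$, is quasi-finite over $T^s$. It comes from characteristic zero, so the lengths of its fibres are bounded independently of $p$. The same then holds for the closed fibres of $Z\to\Spec R$, and we conclude by Nakayama's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{stepB}}

We bound the length of $Z$ from below, and the part of it lost to $\cJ^m$ from above.

\begin{lemma}\label{length}
$\dim\cO(Z)\ge(2^g\lambda^n/n!)\,p^n-o(p^n)$.
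\end{lemma}

\begin{proof}
The fibrewise Euler characteristic of $\cV$ is $-(n+g-1)$, so $Z$ is a degeneracy locus of the expected codimension $n+g$. The corank is one, so $Z$ is locally cut out by $n+g$ equations. Porteous' formula and the bound of multiplicities by lengths \cite[Theorem 14.4, Proposition 7.1]{Fu} give
\[
\dim\cO(Z)\ge\deg c_{n+g}(-R\varpi_*\cV).
\]

We compute this degree in $\ell$-adic cohomology, after pulling back to the reduction of a fixed resolution of $T$. Scaling $\theta$ to zero shows that $C^{-1}(\cE,\theta)$ has the Chern classes of $F^*\cE$. Write $c_1(\cE)=d[pt]+\beta$ with $\beta\in H^2(T)$, and
\[
\operatorname{ch}(\cE)\exp(-c_1(\cE)/2)=\chi_0+\chi_1+\chi_2,\qquad\chi_i\in H^i(X')\otimes H^*(T).
\]
Then $\operatorname{ch}\cV=F^*(\chi_0+\chi_1+\chi_2)\exp\bigl(\beta/2-d[pt]/2-c_1(\mathcal P)\bigr)$.

The map $p^{-1/2}F^*$ is a symplectic isomorphism on $H^1$. It identifies the cohomology rings of $X'\times\Pic^0X'$ and $X\times\Pic^0X$, respecting $[pt]$, $c_1(\mathcal P)$ and the theta class $\Theta$. Under this identification $F^*\chi_i$ becomes $p^{i/2}\chi_i$. By Grothendieck-Riemann-Roch, our degree is thus a polynomial in $\sqrt p$ whose coefficients are intersection numbers independent of $p$.

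The class $\chi_1$ has cohomological degree at least three along $T$. The class $\chi_2$ is $-\lambda[pt]$ plus terms of degree at least four along $T$. The total degree along $T$ must be $2n$. So the highest possible power is $p^n$, and only $p\lambda$ and the terms of degree zero along $T$ contribute to it. Their contribution is
\[
\deg\frac{(p\lambda+2\Theta)^{n+g}}{(n+g)!}=\frac{2^g\lambda^n}{n!}\,p^n .\qedhere
\]
\end{proof}

\begin{lemma}\label{boundary}
For fixed $m$, $\dim\cO(Z)/\cJ^m\cO(Z)=O(p^{n-1})$.
\end{lemma}

\begin{proof}
Cover $T$, over $\C$, by finitely many affine opens $T_0$ over which $\det\cE$ is the pull-back of $\omega'$. It suffices to treat $Z_0=Z\cap(T_0\times\{\mathscr L\})$ for one two-torsion bundle $\mathscr L$.

We first find a nonzero $t\in\cO(T_0)$, defined over $\C$, with $t^n\in\cJ\cO(Z_0)$. The generic member of the family is a line bundle on the spectral curve $\xi^2=0$. Line bundles on curves are unobstructed, so it extends to the curve $\xi^2=\epsilon q_j'$, where $\epsilon^2=0$. First order deformations of the family form an $\cO(T_0)$-module compatible with localization. Clearing denominators, we get $t\ne0$ and, for each $j$, a deformation over $T_0[\epsilon]$ with $\tr\theta_\epsilon=0$ and $\theta_\epsilon^2=\epsilon\,tq_j'$.

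Since $\theta_\epsilon^4=0$, we may apply $C^{-1}$ when $p\ge5$. Over $Z_0$ we get a deformation of our flat bundles with traceless residues of square zero, and with $\psi^2=\epsilon\,tq_j^p$. Lift the Hodge line over each of two affine opens covering $X$. This gives operators $\partial^2-q-\epsilon\phi$ and $\partial^2-q-\epsilon\phi^+$, where $\phi,\phi^+$ are sections of $\omega\otimes\Omega$. Changing the lift by a section $v$ of $\omega^{-1}$ changes $\phi$ by $-\frac12\Delta v$. So $\phi$ defines a class in $\cH\otimes_S\cO(Z_0)$, and $\rho_i(\phi)=t\delta_{ij}$ by Lemma \ref{periods}. The Cauchy-Binet formula gives $t^n\in\cJ\cO(Z_0)$.

It remains to bound the length of $\mathcal Q_0=\mathcal Q|_{Z_0}/t^{mn}$. View $\cE$ as a module over the square zero extension $\cO\oplus\omega'^{-1}$. Over $\C$ it has a presentation
\[
\cE_1\otimes\cO_{T_0}\to\cE_0\otimes\cO_{T_0}\to\cE\to0,
\]
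where $\cE_0,\cE_1$ are fixed sums of twists of $\cO\oplus\omega'^{-1}$ by line bundles. The first map is a finite sum of constant maps multiplied by fixed functions on $T_0$. Now $\cV^*\otimes\Omega$ is the twist of $C^{-1}(\cE)$ by a line bundle $\mathcal G$ of degree $O(p)$. Apply the right exact functor $H^1(X,C^{-1}(\cdot)\otimes\mathcal G)$. We get a presentation of $\mathcal Q|_{Z_0}$ with $O(p)$ generators, whose entries are linear combinations of those fixed functions.

We may assume that $t$ is not a unit. Fix over $\C$ a Noether normalization of $\cO(T_0)/t^{mn}$, which is a polynomial ring in $n-1$ variables. Over its reduction, $\mathcal Q_0$ is a module of finite length, presented with $O(p)$ generators and entries of bounded degree. Its Fitting ideal has finite colength and is generated in degree $O(p)$. By B\'ezout's theorem, the colength is $O(p^{n-1})$. This ideal kills $\mathcal Q_0$. Finally, $\mathcal Q_0$ is cyclic over $\cO(T_0)/t^{mn}$, so it has a bounded number of generators over the polynomial ring. Hence its length is $O(p^{n-1})$.
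\end{proof}

By Lemma \ref{finite}, $\dim\cJ^m\cO(Z)\le e\dim\cJ^mR$. Lemmas \ref{length} and \ref{boundary} now give
\[
\mu(\cJ^m)\ge\frac{2^g\lambda^n}{e\,n!}>0
\]
for every $m$. This proves Theorem \ref{stepB}. \qed

\section{Appendix: Periods of the $p$-curvature and ordinary liftings}

We prove the two lemmas of \S\ref{outline}. Apart from the formulation, they go back to \cite[Ch.~II]{Mo1} and \cite[\S3]{LSYZ}.

\begin{proof}[Proof of Lemma \ref{periods}]
(1) The connection changes by $\epsilon N$, where $N\bs=0$ and $N\partial\bs=\phi\bs$. So $\psi$ changes by $\epsilon\,(\operatorname{ad}\partial)^{p-1}N$. Since $\psi$ is horizontal, $\frac12\tr\psi^2$ changes by $\epsilon\,\partial^{p-1}\tr(\psi N)=\epsilon\,\partial^{p-1}(h\phi)$.

(2) The operator $\Delta$ is skew-adjoint and kills $h$, so $h\Delta v$ is a derivative. Hence $\partial^{p-1}(h\phi)=\partial^{p-1}(h\phi^+)$, and this depends only on the class. The operator $-\partial^{p-1}$ is the $p$-th power of the Cartier operator, extended $S$-linearly. It sends local sections of $\omega^p\otimes\Omega$ to $p$-th powers of local sections of $\omega\otimes\Omega$. So the $\rho_j$ are well defined.

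Let $\Res$ denote the sum of the residues outside the first open set of the cover. Put
\[
\langle(v,\phi,\phi^+),(\tilde v,\tilde\phi,\tilde\phi^+)\rangle=\Res(v\tilde\phi^+-\tilde v\phi).
\]
Skew-adjointness of $\Delta$ shows that this is a well defined alternating form on $\cH$. It is perfect by Serre duality. For a section $w$ of $\omega^{-1}$ on the overlap, $(w^ph,0,0)$ is a cocycle. Compatibility of the Cartier operator with residues gives
\begin{equation}\label{dual}
\langle(w^ph,0,0),\phi\rangle=-\sum_j(\Res wq_j)^p\rho_j(\phi).
\end{equation}
Thus each $\rho_j$ is the pairing with such a cocycle, and these cocycles are mutually orthogonal.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dictionary}]
(1) At a marked point $\psi$ is minus the residue, so it is nonzero. If it vanishes at another point, then it vanishes there to order at least $p$, being horizontal. Then all the $\partial^{p-1}(hq_i)$ vanish at that point. Since $B$ has no base points, $J=0$. So ordinary points are admissible.

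By Tate's theorem on finite complete intersections \cite[Appendix]{MR}, the trace of $R$ is $J$ times a generator of $\operatorname{Hom}_k(R,k)$. So $J$ annihilates the nilradical. At an ordinary point the local ring is $k$ and $J$ is a unit. At any other point $J$ is nilpotent, so $J^2=0$. Hence $\dim J^2R=\Nord$.

At an admissible point, a horizontal traceless endomorphism commutes with the nowhere vanishing nilpotent $\psi$, so it is a regular horizontal multiple of $\psi$. Thus the local solutions of $\Delta v=0$ in $\omega^{-1}$ are the $w^ph$, with $w$ a local section of $\omega^{-1}$. So $(w^ph,0,0)$ is a coboundary only if $w$ is one. By \eqref{dual}, the $\rho_j$ are linearly independent at this point, and $\cJ$ is the unit ideal there. This gives $\Nadm\le\dim\cJ^mR$.

(2) By \cite[Proposition 3.1, Lemmas 3.2 and 3.4]{LSYZ}, the extensions of flat bundles
\[
0\to(F^*L^{-1},\nabla_{can})\to H\to(F^*L,\nabla_{can})\to0
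\]
form a vector space of dimension $n+1$. The Frobenius pull-backs form a hyperplane in it, and $C^{-1}(E,\theta)$ identifies the $W_2$-liftings with a nontrivial translate of this hyperplane. So the liftings correspond bijectively to the extensions with nonzero $p$-curvature, up to scalars. An admissible lifting gives the admissible point $\mathbb P(H)$, which determines the extension up to a scalar.

Conversely, lift an admissible point to a flat bundle $H_0$ with trivial determinant and Hodge line $L$. Let $M=\ker\psi$. Then $\psi$ is a horizontal isomorphism $M^{-1}\cong M\otimes F^*\omega$. So the flat line bundle $\mathscr L=M\otimes F^*L$ has trivial square, and $H_0\otimes\mathscr L$ is an extension as above with nonzero $p$-curvature. The corresponding lifting is admissible.

Finally, $h$ is the component $Fil\to(H/Fil)\otimes F^*\omega$ of $\psi$, so it is a nonzero constant multiple of $s^2$. Up to a constant, the map \eqref{ordinary} is therefore Serre dual to the map on $B$ that multiplies by $h$ and applies the Cartier operator. By Lemma \ref{periods}, this map is bijective exactly when $J\ne0$.
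\end{proof}

\end{document}
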